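\documentclass{amsart}
\usepackage{amssymb}

\newcommand\RR{\mathbb{R}}
\newcommand\Cx{\mathbb{C}}
\newcommand\im{\operatorname{Im}}
\newcommand\re{\operatorname{Re}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Id{\mathrm{Id}}
\newcommand\Diff{\mathrm{Diff}}
\newcommand\Op{\operatorname{Op}}
\newcommand\ep{\epsilon}
\newcommand\pa{\partial}
\newcommand\CI{\mathcal{C}^\infty}
\newcommand\dCI{\dot{\mathcal{C}}^\infty}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cE{\mathcal{E}}
\newcommand\cI{\mathcal{I}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cR{\mathcal{R}}
\newcommand\cT{\mathcal{T}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\newcommand\sH{\mathsf{H}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}
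\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}

\title[Resolvent estimates without evenness]{High energy resolvent
estimates on conformally compact spaces without evenness, and the
optimality of strips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the non-trapping bound $O(|\sigma|^{-1})$ for the continued
resolvent, in strips of arbitrary depth, for every non-trapping
polyhomogeneous conformally compact metric. The metric need not be
even, and its curvature at infinity may vary. The proof replaces the
equation by an overdetermined system for derivatives of the solution,
for which a single weight works at both radial sets. We also show that
strips cannot be enlarged. A perturbation of an even metric which
vanishes to infinite order at infinity can place resonances near any
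sequence whose imaginary parts tend to $-\infty$. Thus smooth even
non-trapping metrics need not have a logarithmic resonance-free region,
and their resonance counting functions obey no upper bound.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the high energy behavior of the resolvent on
non-trapping conformally compact spaces. For even asymptotically
hyperbolic metrics, Vasy \cite{Vasy} proved the optimal bound
$O(|\sigma|^{-1})$ in every horizontal strip. We remove the evenness
assumption, and with it the assumptions that the compactified metric is
smooth and that the curvature at infinity is constant. We then show
that the conclusion fails in any region whose depth tends to infinity,
already for even metrics.

We first describe the metrics. Let $X_0$ be a compact connected
manifold of dimension $n\geq2$, with boundary $Y$ and boundary defining
function $x\leq1$. We consider Riemannian metrics on $X_0^\circ$ which
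in a collar neighborhood of $Y$ are given by
\begin{equation}\label{eq:metric}
g=\frac{\kappa(y)^{-2}dx^2+g_Y+e}{x^2}.
\end{equation}
Here $0<\kappa\in\CI(Y)$, $g_Y$ is a smooth metric on $Y$, and the
symmetric tensor $e$ tends to $0$ at $Y$. We call $g$
\emph{polyhomogeneous} if $e$ has a full asymptotic expansion in terms
$x^z(\log x)^le_{z,l}(y)$ with $\re z>0$. This includes all metrics for
which $x^2g$ is a smooth metric on $X_0$, as well as the expansions
satisfied by conformally compact Einstein metrics \cite{CDLS}. We
reserve the name \emph{asymptotically hyperbolic} for the case where
$x^2g$ is smooth and $\kappa=1$. Such a metric is \emph{even} if in some
collar it equals $x^{-2}(dx^2+g_x)$, with $g_x$ a family of metrics on
$Y$ which is smooth in $x^2$. The metric is \emph{non-trapping} if no
complete geodesic lies in a compact subset of $X_0^\circ$. Extend
$\kappa$ to a positive smooth function on $X_0$, independent of $x$
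near $Y$, and put
$$
\kappa_0=\min_Y\kappa,\qquad \rho=x^{1/\kappa},\qquad
\cR(\sigma)=\Big(\Delta_g-\frac{\kappa_0^2(n-1)^2}{4}-\sigma^2\Big)^{-1},
\quad\im\sigma\gg0.
$$

Mazzeo and Melrose \cite{MM} continued $\cR(\sigma)$ to the complement
of a discrete set for asymptotically hyperbolic metrics, and Borthwick
\cite{Borthwick-var} treated variable $\kappa$. By the work of
Guillarmou \cite{Gui}, evenness cannot be dropped from the
\emph{meromorphic continuation} to all of $\Cx$. The obstruction lies
on the imaginary axis, however, and leaves the high energy question
open. On the real axis, estimates for general ends go back to Cardoso
and Vodev \cite{CV}; see also W.~Wang \cite{WWang} for recent cut-off
estimates with trapping. For non-even metrics, semiclassical
parametrices were constructed by Melrose, S\'a Barreto and Vasy
\cite{MSV}, Chen and Hassell \cite{CH}, Y.~Wang \cite{Wang-rad}, and,
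for variable $\kappa$, S\'a Barreto and Wang \cite{SW}. The bound that
these constructions give in strips is $O(|\sigma|^M)$ for some $M$.
Y.~Wang \cite{Wang-sharp} reached $M=-1$ on simply connected
asymptotically hyperbolic spaces of non-positive curvature, and stated
the expectation that non-trapping is enough. Our first result confirms
this, in a larger class of metrics.

Below $L^2=L^2(X_0,dg)$, and $\dCI(X_0)$ consists of the smooth functions
vanishing to infinite order at $Y$. We write $H^s_h(X_0)$ for the
semiclassical Sobolev space of extendible distributions, defined using
the given smooth structure of $X_0$ and a smooth density.

\begin{thm*}[See Theorem~\ref{thm:strip} for the full statement]
Let $g$ be polyhomogeneous and non-trapping, and let $a,b>C>0$. Then
$\rho^b\cR(\sigma)\rho^a$ continues holomorphically to
$|\im\sigma|<C$, $|\re\sigma|\gg0$, and there
$$
\|\rho^b\cR(\sigma)\rho^a\|_{L^2\to L^2}\leq\tilde C|\sigma|^{-1}.
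$$
If $g$ is asymptotically hyperbolic, even or not, then for
$s>\frac12+2C$ and $f\in\dCI(X_0)$,
\begin{equation}\label{eq:main-Hs}
\|x^{-(n-1)/2+\imath\sigma}\cR(\sigma)f\|_{H^s_{|\sigma|^{-1}}(X_0)}
\leq\tilde C|\sigma|^{-1}
\|x^{-(n+1)/2+\imath\sigma}f\|_{H^{s-1}_{|\sigma|^{-1}}(X_0)}.
\end{equation}
\end{thm*}

The estimate \eqref{eq:main-Hs} is the counterpart of that of
\cite{Vasy}, with regularity in $x$ replacing regularity in $x^2$. The
latter is special to even metrics, and we do not reprove it. Nor do we
discuss the estimates in sectors or the outgoing property proved in
\cite{Vasy}.

Smooth non-trapping problems on Euclidean space have logarithmic
resonance-free regions \cite{Martinez}, and one would like the same
here. This turns out to be false.

\begin{thm*}[See Theorem~\ref{thm:res} and Corollary~\ref{cor:res}]
Let $g_0$ be even and non-trapping, and let $\Phi_1,\Phi_2$ be
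increasing functions tending to $+\infty$. There is an even
non-trapping metric $g$, arbitrarily close to $g_0$ and with the same
Taylor series at $Y$, which has infinitely many resonances in
$\im\sigma>-\Phi_1(|\re\sigma|)$, and at least $\Phi_2(t)$ resonances in
$|\sigma|\leq t$ for all large $t$.
\end{thm*}

The counting function is $O(t^n)$ for exactly hyperbolic ends
\cite{CuV,Borthwick-count}, and for even real-analytic ends by a theorem
of J\'ez\'equel \cite{Jez}. So in the latter theorem analyticity cannot
be replaced by smoothness, even at the cost of a weaker bound.

We now explain the method. After conjugation by $\rho^{-\imath\sigma}$,
suitably corrected, outgoing solutions are polyhomogeneous, while
incoming ones carry the factor $\rho^{2\imath\sigma}$. When
$\im\sigma<0$ this factor decays, so no weight admits the former and
excludes the latter. We therefore apply finitely many differential
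operators which annihilate the outgoing expansion to high order. The
resulting functions solve a system with scalar principal symbol. Its
subprincipal symbol has no sign. But the system is overdetermined, and
at each radial set the additional equations eliminate the components
for which the sign is unknown. A single positive commutator estimate
then suffices. We need neither an extension across $Y$ nor a parametrix
for the resolvent.

The argument draws on the following earlier ideas:
\begin{enumerate}
\item Melrose's radial point estimates \cite{Melrose-sc}, as used by
Vasy \cite{Vasy}, and their version for modules of test operators, due
to Hassell, Melrose and Vasy \cite{HMV}.
\item The detection of expansions by polynomials in $x\pa_x$
\cite{Melrose-APS}.
\item Commutation with transversal derivatives as a means of reaching
deeper strips, used by Warnick \cite{Warnick} in a setting which covers
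even metrics.
\item The averaging of a subprincipal symbol along the flow
\cite{Sjostrand}.
\end{enumerate}
The second theorem rests on the effect of a small and distant bump on
resonances, which is familiar in one-dimensional models; see for
instance \cite{Flea}.

Section~\ref{sec:notation} fixes notation. In Section~\ref{sec:spaces}
we derive the system, and in Section~\ref{sec:micro} we prove the
estimates for it. Both theorems are proved in
Section~\ref{sec:results}.

\section{Notation}\label{sec:notation}
Let $\cA$ be the space of smooth functions on $X_0^\circ$ which remain
bounded under repeated application of smooth vector fields tangent to
$Y$. Define $\cB\supset\cA$ in the same way using vector fields
vanishing at $Y$, called $0$-vector fields. For $\gamma>0$ let
$\cE_\gamma$ consist of the functions which near $Y$ are finite sums
$$
\sum x^z(\log x)^la_{z,l}(y)+x^\gamma a,\qquad
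\re z>0,\quad a_{z,l}\in\CI(Y),\quad a\in\cA.
$$
We say that $g$ \emph{has an expansion to order $\gamma$} if
\eqref{eq:metric} holds and the coefficients of $e$ with respect to
$dx,dy$ lie in $\cE_\gamma$. A polyhomogeneous metric has an expansion
to every order.

Up to Subsection~\ref{subsec:beyond}, $\im\sigma$ lies in a bounded
interval, $\re\sigma$ is large and positive, and $h=1/\re\sigma$.
Functions and operators may depend on $\sigma$. Membership in a class,
as well as the notation $\lesssim$, is then understood to be uniform in
$\sigma$. We let $\Diff^m$ be the span over $\cA$ of products of at most
$m$ operators $hV$, with $V$ a $0$-vector field. An omitted order means
that the order is arbitrary.

The metric $g$ has bounded geometry, as one sees in the charts
$(x,y)=(x_1X,y_1+x_1Y')$ centered at points $(x_1,y_1)$. Let $H^s$ be the
corresponding semiclassical Sobolev spaces, based on $L^2$ and the
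operators $hV$. These should be distinguished from $H^s_h(X_0)$. Let
$\Psi^m$ be the semiclassical pseudodifferential operators whose symbols
are uniformly bounded in $S^m$ in these charts, and whose kernels are
supported within a bounded distance of the diagonal. We use the
boundedness $\Psi^m:H^s\to H^{s-m}$ and the usual rules for the
principal symbols of products, adjoints and commutators. Their proofs
are local and give uniform constants; see \cite{Shubin,Zworski}.
Principal symbols are taken modulo $O(h)$, and $[\Op(a),\Op(b)]$ has
symbol $-\imath h\sH_ab$ modulo $O(h^2)$.

\section{Conformally compact spaces}\label{sec:spaces}
In this section and the next, $g$ is non-trapping and has an expansion
to order $\gamma$.

\subsection{From the Laplacian to the conjugated operator}
Choose vector fields $Z_1,\dots,Z_r$ spanning $TY$, and let
$\theta=x\pa_x-\frac{n-1}2$. We cut off $Z_i$ and $x\pa_x$ away from
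$Y$. Identities computed near $Y$ then hold globally, up to operators
with coefficients compactly supported in $X_0^\circ$. A product of $|I|$
of the $Z_i$ is written $Z^I$.

The space $\cE_\gamma$ is an algebra and is preserved by $0$-vector
fields. By the Neumann and binomial series, the inverse and the density
of $x^2g$ differ from their boundary values by elements of
$\cE_\gamma$. Hence near $Y$
$$
\Delta_g=-\kappa^2\theta^2+\frac{\kappa^2(n-1)^2}4+x^2\Delta_{g_Y}
+\sum_{|I|+k\leq2}a_{I,k}(xZ)^I\theta^k,\qquad a_{I,k}\in\cE_\gamma.
$$
Define $\tau=\sigma+O(h)\in\CI(X_0)$ by
$\tau^2=\sigma^2-(\kappa^2-\kappa_0^2)(n-1)^2/4$, and set
$$
P_\sigma=\rho^{\imath\tau}
\Big(\Delta_g-\frac{\kappa_0^2(n-1)^2}4-\sigma^2\Big)\rho^{-\imath\tau},
\qquad L=h^2P_\sigma.
$$
The conjugation replaces $\theta$ by $\theta-\imath\tau/\kappa$ and
$xZ_i$ by $xZ_i-\imath x\log x\,Z_i(\tau/\kappa)$. Therefore
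\begin{equation}\label{eq:L}
L=\ell\,h\theta+\sum T+L_\infty,\qquad
\ell=2\imath h\kappa\tau-\kappa^2h\theta,\qquad
L_\infty\in x^\gamma\Diff^2,
\end{equation}
where the sum consists of finitely many terms
\begin{equation}\label{eq:T}
T=x^z(\log x)^la(y)(hZ)^I(h\theta)^k,\qquad |I|+k\leq2.
\end{equation}
In each term $a$ is bounded in $\CI(Y)$, the exponents are independent
of $\sigma$, and either $\re z>|I|$, or $z=|I|=2$ and $l=0$.

Let $\phi=\log\rho$. The principal symbol of $L$ at a covector $\zeta$
is $p=|\zeta-d\phi|_g^2-1$. We shall use weights
\begin{equation}\label{eq:weight}
w=e^{-\psi(\phi)},\qquad
\psi\text{ real},\quad\psi'\text{ bounded with all its derivatives}.
\end{equation}
The operator $wLw^{-1}+h^2\sigma^2$ has the form $e^{-\Theta}A'e^\Theta$,
where $A'$ is formally self-adjoint with symbol $p+1$, and
$\Theta=\psi(\phi)+\phi\im\tau$. Also
$h^2\sigma^2=1+2\imath h\im\sigma+O(h^2)$. Thus
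\begin{equation}\label{eq:scalar}
wLw^{-1}=A_0+hA_1,\qquad
-\im\mathsf a_1=2\im\sigma+(\psi'(\phi)+\im\sigma)\sH_p\phi.
\end{equation}
Here $A_0$ is formally self-adjoint with symbol $p$, and $A_1$ is a
first order operator with coefficients in $\cB$ and symbol
$\mathsf a_1$.

\subsection{The radial sets and the global dynamics}
Write $\zeta=\xi\,dx/x+\eta\cdot dy/x$ and $\nu=\kappa\xi-1$. For bounded
$(\xi,\eta)$ we have $p=\nu^2+|\eta|_{g_Y}^2-1+o(1)$ as $x\to0$, and the
same holds after applying $0$-vector fields and fiber derivatives. Since
$$
\sH_p=\pa_\xi p\,(x\pa_x+\eta\pa_\eta)
-\big((x\pa_x+\eta\pa_\eta)p\big)\pa_\xi
+x(\pa_\eta p\,\pa_y-\pa_yp\,\pa_\eta),
$$
on $\Sigma=\{p=0\}$ we obtain, modulo $o(1)$,
\begin{equation}\label{eq:flow}
\begin{gathered}
\sH_p\phi=2\nu,\qquad \sH_p\nu=-2\kappa(1-\nu^2),\\
\sH_p\log x=2\kappa\nu,\qquad \sH_p^2\log x=-4\kappa^2(1-\nu^2).
\end{gathered}
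\end{equation}
For small $\delta>0$ let
$$
\Omega^\pm_\delta=\Sigma\cap\{x<\delta,\ \pm\nu>1-\delta\},\qquad
\Omega_\delta=\Omega_\delta^+\cup\Omega_\delta^-.
$$
These are neighborhoods of the incoming ($+$) and outgoing ($-$) radial
sets. As $\delta\to0$ we have $\eta=o(1)$ on both,
$\xi=2/\kappa+o(1)$ on $\Omega^+_\delta$, and $\xi=o(1)$ on
$\Omega^-_\delta$.

\begin{lemma}\label{lemma:time}
For each $\delta$, the total time that a bicharacteristic in $\Sigma$
spends outside $\Omega_\delta$ is bounded independently of the
bicharacteristic.
\end{lemma}

\begin{proof}
By \eqref{eq:flow} we can choose $x_1<\delta$ such that on
$\Sigma\cap\{x\leq x_1\}$,
$$
\sH_p\log x=0\Rightarrow\sH_p^2\log x<0,\qquad
|\nu|\leq1-\delta\Rightarrow\sH_p\nu\leq-\kappa_0\delta.
$$
By the first implication, the times at which $x\geq x_1$ form an
interval. Its length is uniformly bounded. Indeed, bicharacteristics
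project to geodesics, and a limit of longer and longer segments,
centered at their midpoints, would be a complete geodesic in
$\{x\geq x_1\}$. There are at most two complementary intervals. On each
of them the second implication shows that $\nu$ passes through
$[-1+\delta,1-\delta]$ at most once, in time at most
$2/(\kappa_0\delta)$.
\end{proof}

\subsection{The overdetermined system}\label{subsec:system}
The construction depends on a number $\ep>0$, an integer $N$, and monic
polynomials $q_j$. These satisfy $q_j=1$ for $j\geq N$, and
$q_j(t)=t\tilde q_j(t)$ for $0\leq j<N$. We also assign an integer
$\mu\geq1$ to each term \eqref{eq:T}. Two choices will be used.

\smallskip\noindent
\emph{The general case.} Let $N\geq1$, $\ep N<\kappa_0\gamma$ and
$\ep<\kappa_0$. Assume also $\ep<\kappa_0(\re z-|I|)$ for all terms with
$\re z>|I|$. Take $\mu=1$, and define by downward induction
$$
\tilde q_j(t)=q_{j+1}(t)\prod_Tq_{j+1}(t-z)^{l+1}.
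$$

\noindent
\emph{The asymptotically hyperbolic case.} Here $\rho=x$ and
$\tau=\sigma$. Let $N\geq0$ and $\ep=1$, and use Taylor expansions with
$\gamma=N+1$. Then $l=0$ and $z$ is a positive integer in every term.
Take $\mu=z$ and
$$
q_j(t)=t(t-1)\cdots(t-(N-j-1)).
$$

In both cases, for $j<N$ and every term \eqref{eq:T},
\begin{equation}\label{eq:divide}
q_{j+1}\mid q_j,\qquad
q_{j+\mu}(t)\mid\tilde q_j^{\,(l')}(t+z)\quad\text{for }0\leq l'\leq l.
\end{equation}

Set $M_0=\rho^\ep$ and $M_i=hxZ_i$ for $1\leq i\leq r$. For a word $\beta$
in the letters $0,\dots,r$, let $M_\beta$ be the corresponding product,
$|\beta|$ the length of $\beta$, and $o(\beta)$ the number of its non-zero
letters. Let $\cJ_j^m$ be the span of the products of elements of
$\Diff$ which have total order at most $m$, and in which at least $j$
factors are among the $M_i$. An element of $\Diff^m$ supported in a
compact subset of $X_0^\circ$ belongs to every $\cJ^m_j$. Near $Y$, for
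$a\in\cA$ and $i,i'\geq1$,
\begin{gather*}
[h\theta,M_0]=h\ep\kappa^{-1}M_0,\qquad [h\theta,M_i]=hM_i,\qquad
[M_i,a]=hx(Z_ia),\\
[M_i,M_0]=h\ep x\log x\,Z_i(\kappa^{-1})M_0,\qquad
[M_i,M_{i'}]=h^2x^2[Z_i,Z_{i'}].
\end{gather*}
In both cases $x$ and $x\log x\,Z_i(\kappa^{-1})$ lie in $\cA M_0$. The
Leibniz rule therefore gives
\begin{equation}\label{eq:filter}
\cJ_j^m\cJ_k^{m'}\subset\cJ_{j+k}^{m+m'},\qquad
[\cJ_j^m,\cJ_k^{m'}]\subset h\cJ_{j+k}^{m+m'-1}.
\end{equation}
Moving the factors $M_i$ to the right, and using induction on $m$, we get
$\cJ_j^m=\sum_{|\beta|=j}\Diff^{m-o(\beta)}M_\beta$. By our choices, each
term \eqref{eq:T} is in $\cJ^2_\mu$, and remains so if its power of
$\log x$ is lowered. Moreover $L_\infty\in\cJ_N^2\cap\cJ_1^2$.

Let $d_j=\deg q_j$ and $Q_j=h^{d_j}q_j(\theta)$. Let
$\tilde Q_j=h^{d_j-1}\tilde q_j(\theta)$ for $j<N$, and $\tilde Q_N=1$.
For $|\beta|=j\leq N$ define
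$$
G_\beta=M_\beta Q_j,\qquad\tilde G_\beta=M_\beta\tilde Q_j,
$$
and denote their orders by $m_\beta$ and $\tilde m_\beta$. We call $j$
the \emph{level}. Finally, put
$$
\cI_j^m=\sum_{k=j}^N\cJ_k^{m-d_k}Q_k
=\sum_{j\leq|\beta|\leq N}\Diff^{m-m_\beta}G_\beta .
$$
Parts (i) and (ii) of the next lemma give a triangular system for the
functions $G_\beta v$. Parts (iii) and (iv) are the additional
equations.

\begin{lemma}\label{lemma:system}
Let $|\beta|=j\leq N$.
\begin{enumerate}
\item $[L,G_\beta]\in h\cI_j^{m_\beta+1}$. For the empty word,
$[L,G_\emptyset]\in h\cI_1$.
\item If $j=N$, then with $c_\beta=\ep(N-o(\beta))+\kappa\,o(\beta)$,
$$
[L,G_\beta]-2\imath hc_\beta G_\beta\in
h\sum_{|\beta'|=N}(\cJ_1+\Diff\,h\theta+h\Diff)G_{\beta'}.
$$
\item If $j<N$, then
$\tilde G_\beta L-\ell G_\beta\in h\cI_j^{m_\beta}+\cI_{j+1}^{m_\beta+1}$.
\item With $S_j=h^{d_0-d_j}(q_0/q_j)(\theta)$, we have
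$S_jG_\beta-M_\beta G_\emptyset\in h\cI_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a term $T$, let $T_{l'}\in\cJ^2_\mu$ be obtained from it by
replacing $l$ by $l-l'$. For any polynomial $q$ we have, near $Y$,
\begin{equation}\label{eq:qT}
q(\theta)T=\sum_{l'=0}^l\binom l{l'}T_{l'}\,q^{(l')}(\theta+z).
\end{equation}
Let $j<N$. Taking $q=\tilde q_j$ and using \eqref{eq:divide}, we find
$\tilde G_\beta T\in\cI_{j+1}^{m_\beta+1}$. The same holds for
$\tilde G_\beta L_\infty$, since $L_\infty\in\cJ_N^2$. Near $Y$ the
operator $\ell$ commutes with $\theta$, so
$$
\tilde G_\beta\,\ell\,h\theta=M_\beta\ell Q_j
=\ell G_\beta+[M_\beta,\ell]Q_j.
$$
Together with \eqref{eq:filter}, this proves (iii).

Next take $q=q_j$ in \eqref{eq:qT} and subtract $Tq_j(\theta)$. The
polynomials which occur are $q_j(t+z)-q_j(t)$ and $q_j^{(l')}(t+z)$,
$1\leq l'\leq l$. They have degree less than $d_j$, and by
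\eqref{eq:divide} they are divisible by $q_{j+\mu}$. Hence
$M_\beta[T,Q_j]\in h\cI_{j+1}^{m_\beta+1}$. Both $[L_\infty,Q_j]$ and
$[\ell h\theta,Q_j]$ lie in $h\cJ_N^{d_j+1}$, the latter because it
vanishes near $Y$. Now (i) follows from \eqref{eq:filter} and
$$
[L,G_\beta]=[L,M_\beta]Q_j+M_\beta[L,Q_j].
$$
The first term is absent for the empty word, and the second for $j=N$.

For (ii), note that $L-\ell h\theta\in\cJ_1$. Its commutator with
$M_\beta$ thus lies in $h\cJ_{N+1}$, which is an allowed error. It
remains to consider
$$
[\ell h\theta,M_\beta]=\ell[h\theta,M_\beta]+[\ell,M_\beta]h\theta.
$$
The last term is in $h\cJ_Nh\theta$, and is an allowed error after
$h\theta$ is commuted past the $M_{\beta'}$. In the first term,
$[h\theta,M_\beta]=h\kappa^{-1}c_\beta M_\beta$ modulo
$h^2\cJ_N+h\cJ_{N+1}$, and $\ell=2\imath\kappa$ modulo
$\Diff\,h\theta+h\Diff$. This gives (ii). Finally, the operator in (iv)
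is $[S_j,M_\beta]Q_j$.
\end{proof}

\section{Microlocal analysis}\label{sec:micro}

\subsection{Function spaces}
For $s\in\RR$ and $w$ as in \eqref{eq:weight}, let $\cX_w^s$ and
$\cY^s_w$ be the spaces of distributions on $X_0^\circ$ with finite norms
$$
\|v\|_{\cX_w^s}=\sum_{|\beta|\leq N}\|wG_\beta v\|_{H^{s-m_\beta}},\qquad
\|v\|_{\cY_w^s}=\sum_{|\beta|\leq N}
\|w\tilde G_\beta v\|_{H^{s-\tilde m_\beta}}.
$$
They are complete, and
\begin{equation}\label{eq:incl}
\|\rho^{\ep N}wv\|_{H^s}\leq\|v\|_{\cX^s_w}\lesssim\|v\|_{\cY^s_w}
\lesssim\|wv\|_{H^s}.
\end{equation}
The first inequality comes from the word consisting of $N$ zeros. For
the second, write
$G_\beta=h\theta\tilde G_\beta+[M_\beta,h\theta]\tilde Q_j$ when $j<N$. By
Lemma~\ref{lemma:system}(iii) at levels below $N$, and (i) at level $N$,
the map $L:\cX^s_w\to\cY^{s-2}_w$ is bounded.

\begin{prop}\label{prop:apriori}
Suppose that for some $c>0$,
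\begin{equation}\label{eq:threshold}
-2\im\sigma+c\leq\psi'\leq\ep N-c.
\end{equation}
Then there is $h_0>0$ such that for $h<h_0$,
$$
\|v\|_{\cX^s_w}\lesssim h^{-1}\|Lv\|_{\cY_w^{s-2}},\qquad v\in\cX^s_w.
$$
The constant and $h_0$ depend on $\psi$ only through $c$ and the bounds
in \eqref{eq:weight}.
\end{prop}

The proof occupies the next two subsections.

\subsection{Analysis near the radial sets}
Let $\lambda\in(0,1)$, to be chosen independently of $h$, and let
$U=(U_\beta)$ with $U_\beta=\lambda^{N-|\beta|}wG_\beta v$. By
\eqref{eq:scalar} and Lemma~\ref{lemma:system},
\begin{equation}\label{eq:system}
(A_0+hA)U=F,\qquad EU=\tilde F,
\end{equation}
where $A$ and $E$ are matrices of differential operators with
coefficients in $\cB$. Specifically,
$F_\beta=\lambda^{N-|\beta|}wG_\beta Lv$, and $hA$ consists of $hA_1\Id$
and the terms coming from $-[L,G_\beta]$. We express these commutators
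by (ii) at level $N$, by the second statement of (i) at level $0$, and
by the first statement of (i) otherwise. The rows of $E$ are (iii) for
$|\beta|<N$ and (iv) for $|\beta|>0$, multiplied by
$\lambda^{N-|\beta|}w$. The corresponding entries of $\tilde F$ are
$\lambda^{N-|\beta|}w\tilde G_\beta Lv$ and $0$.

Let $\mathsf a$ and $\mathsf e$ be the principal symbols of $A$ and $E$,
and write $\im\mathsf a=(\mathsf a-\mathsf a^*)/2\imath$.

\begin{lemma}\label{lemma:radial}
Under \eqref{eq:threshold} there are $K,\lambda,\delta>0$ such that
$$
\mathsf m:=-\im\mathsf a+K\mathsf e^*\mathsf e\geq c\,\Id
\quad\text{on }\Omega_\delta.
$$
\end{lemma}

\begin{proof}
Split a vector by levels, $u=(u_0,\dots,u_N)$. In (i) and (iii), a row
of level $j$ involves only levels $k\geq j$, and the rescaling
multiplies the corresponding block by $\lambda^{k-j}$. So these matrices
are block diagonal up to $O(\lambda)$, and their diagonal blocks do not
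depend on $\lambda$. Below, $K_0,c_0>0$ and the constants in
$O(\lambda)$ are independent of $\lambda$ and $\delta$, while $o(1)$ refers
to $\delta\to0$ with $\lambda$ fixed. Note that symbols of elements of
$\cJ_1$ are $o(1)$ on $\Omega_\delta$.

On $\Omega^-_\delta$, \eqref{eq:scalar} and \eqref{eq:flow} give
$-\im\mathsf a_1=-2\psi'+o(1)$. By (ii), the commutators add
$\operatorname{diag}(2c_\beta)+o(1)$ at level $N$, and $c_\beta\geq\ep N$
since $\ep\leq\kappa_0$. The symbol of $\ell$ is $2\imath\kappa+o(1)$.
Using only the rows (iii) of $E$, we obtain
\begin{align*}
-\im\langle\mathsf au,u\rangle&\geq2c|u_N|^2-K_0\sum_{j<N}|u_j|^2
-(O(\lambda)+o(1))|u|^2,\\
|\mathsf eu|^2&\geq c_0\sum_{j<N}|u_j|^2-(O(\lambda)+o(1))|u|^2.
\end{align*}

On $\Omega^+_\delta$ we have $-\im\mathsf a_1=2(\psi'+2\im\sigma)+o(1)$,
and by (i) the commutators add nothing to the diagonal entry at level
$0$. The symbol $(\imath\xi)^{d_0-d_j}$ of $S_j$ is bounded away from
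zero, and that of $M_\beta$ is $o(1)$ for $|\beta|>0$. Using only the
rows (iv), we obtain
\begin{align*}
-\im\langle\mathsf au,u\rangle&\geq2c|u_0|^2-K_0\sum_{j>0}|u_j|^2
-(O(\lambda)+o(1))|u|^2,\\
|\mathsf eu|^2&\geq c_0\sum_{j>0}|u_j|^2-o(1)|u|^2.
\end{align*}
Take $K=(K_0+2c)/c_0$, then $\lambda$ small, and then $\delta$ small.
\end{proof}

\subsection{Global estimates}
\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
Fix $K,\lambda,\delta$ as in Lemma~\ref{lemma:radial}. Since $\mathsf m$
is bounded on $\Sigma$, cutoffs in $x$ and $\nu$ give a real function
$f$ with $\mathsf m\geq f\,\Id$ on $\Sigma$ and $f=c$ on
$\Omega_{\delta/2}$. It is bounded with all derivatives in the charts of
Section~\ref{sec:notation}. Put
$$
G=\frac1{t_1}\int_0^{t_1}(t_1-t)\,f\circ e^{t\sH_p}\,dt,
\quad\text{so that}\quad
f+\sH_pG=\frac1{t_1}\int_0^{t_1}f\circ e^{t\sH_p}\,dt.
$$
By Lemma~\ref{lemma:time}, the last expression is at least $3c/4$ on
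$\Sigma$ once $t_1$ is large. Fix such a $t_1$. The coefficients of
$\sH_p$ are uniformly smooth on $\{|p|\leq1\}$, and hence so is $G$.
We can therefore choose a real $\chi\in\CI_c((-1,1))$, equal to $1$ near
$0$, with $\mathsf m+\sH_pG\geq c/2$ on the support of $\chi(p)$.

Let $B\in\Psi^{-\infty}$ be scalar with symbol $b=e^{-G}\chi(p)$. The
commutator $[B,A_0]$ has symbol $-\imath hb\,\sH_pG$, and
$\langle A_0BU,BU\rangle$ is real. Thus \eqref{eq:system} gives
$$
-h^{-1}\im\langle BF,BU\rangle+K\|B\tilde F\|^2
=\re\langle\Op(b^2(\mathsf m+\sH_pG))U,U\rangle+O(h)\|v\|^2_{\cX^s_w}.
$$
The remainders here lie in $h\Psi^{-\infty}$, so the orders of $A$ and
$E$ play no role. The symbol on the right is $cb^2/4$ plus the square of
the smooth Hermitian symbol $b(\mathsf m+\sH_pG-c/4)^{1/2}$. So the
right side is at least $\frac c4\|BU\|^2-O(h)\|v\|^2_{\cX^s_w}$. By
\eqref{eq:incl}, $\|BF\|+\|B\tilde F\|\lesssim\|Lv\|_{\cY^{s-2}_w}$.
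Consequently
\begin{equation}\label{eq:char}
\|BU\|\lesssim h^{-1}\|Lv\|_{\cY_w^{s-2}}+h^{1/2}\|v\|_{\cX^s_w}.
\end{equation}

To treat the elliptic region, write $1=b_1b+b_2p$ with
$b_1\in S^{-\infty}$ and $b_2\in S^{-2}$. This gives
$$
\|U_\beta\|_{H^{s-m_\beta}}\lesssim\|BU_\beta\|
+\|wLG_\beta v\|_{H^{s-m_\beta-2}}+h\|U_\beta\|_{H^{s-m_\beta}}.
$$
By Lemma~\ref{lemma:system}(i) and \eqref{eq:incl}, the middle term is
$\lesssim\|Lv\|_{\cY_w^{s-2}}+h\|v\|_{\cX^s_w}$. Sum over $\beta$, insert
\eqref{eq:char}, and absorb the terms containing $\|v\|_{\cX^s_w}$.
\end{proof}

For $w=\rho^{-\alpha}$ with $\alpha$ constant, we write $\cX^s_\alpha$ and
$\cY^s_\alpha$.

\begin{thm}\label{thm:inverse}
Let $c,\Gamma_0>0$, $s\in\RR$, $|\im\sigma|\leq\Gamma_0$ and
$-2\im\sigma+c\leq\alpha\leq\ep N-c$. For large $\re\sigma$ the operator
$P_\sigma:\cX^s_\alpha\to\cY_\alpha^{s-2}$ is invertible, and
$\|P_\sigma^{-1}\|\lesssim h$. Both assertions are uniform in $\alpha$.
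The inverse is the holomorphic continuation of
$\rho^{\imath\tau}\cR(\sigma)\rho^{-\imath\tau}$ from large $\im\sigma$.
\end{thm}

\begin{proof}
Choose $\Gamma\geq\max(3,\Gamma_0)$ with $\Gamma\geq\ep N-\alpha+1$ for all
$\alpha$ in question. For fixed $\alpha$, consider the connected region
$$
\re\sigma\geq\sigma_0,\qquad
(c-\alpha)/2\leq\im\sigma\leq\Gamma+1,
$$
with $\sigma_0$ large. The spaces do not depend on $\sigma$, and their
norms are locally uniformly equivalent. The family $P_\sigma$ is locally
bounded and has holomorphic coefficients, so it is holomorphic in norm.
It is bounded below by Proposition~\ref{prop:apriori}. By the method of
continuity, it suffices to prove surjectivity, and to identify the
inverse, when $\Gamma\leq\im\sigma\leq\Gamma+1$.

Let $F\in\cY^{s-2}_\alpha$. By \eqref{eq:incl},
$\rho^{-\imath\tau}F\in H^{s-2}$. The spectral theorem and uniform
ellipticity then give
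$$
v=\rho^{\imath\tau}\cR(\sigma)\rho^{-\imath\tau}F\in\rho^{\alpha_-}H^s,
\qquad P_\sigma v=F,\qquad\alpha_-=-\Gamma-2.
$$
Note that $-2\im\sigma+1\leq\alpha_-<\alpha$. Choose $\psi_k$ with
$\psi_k(t)=\alpha t$ for $t\geq-k$, $\psi_k'=\alpha_-$ for $t\leq-k-1$, and
$\alpha_-\leq\psi_k'\leq\alpha$, and with the bounds in \eqref{eq:weight}
uniform in $k$. Let $w_k$ be the corresponding weights. Then
$v\in\cX^s_{w_k}$ by \eqref{eq:incl}. Moreover $w_k\rho^\alpha$ is bounded
in $\cB$ uniformly in $k$, and equals $1$ on any given compact subset of
$X_0^\circ$ for large $k$. Proposition~\ref{prop:apriori} thus bounds
$\|v\|_{\cX^s_{w_k}}$ independently of $k$. Passing to weak limits gives
$v\in\cX^s_\alpha$.
\end{proof}

\section{Results in the conformally compact setting}\label{sec:results}

\subsection{Estimates in strips}
A given strip requires only a finite expansion of the metric.

\begin{thm}\label{thm:strip}
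Let $g$ be non-trapping, with an expansion to order $\gamma$. Let
$0<C<\kappa_0\gamma/2$ and $a,b>C$. Then there are $\sigma_0$ and
$\tilde C$ such that $\rho^b\cR(\sigma)\rho^a$ continues holomorphically
from the upper half plane to $|\im\sigma|<C$, $|\re\sigma|>\sigma_0$.
There, with $h=1/|\re\sigma|$,
\begin{equation}\label{eq:main-L2}
\|\rho^b\cR(\sigma)\rho^a\|_{L^2\to H^2}\leq\tilde C|\sigma|^{-1}.
\end{equation}
If $g$ is asymptotically hyperbolic, then for every $C>0$ and
$s>\frac12+2C$ the estimate \eqref{eq:main-Hs} holds in such a region.
\end{thm}

\begin{proof}
By complex conjugation we may assume $\re\sigma>0$. Choose $a'\in(C,a)$
and $b'\in(C,b)$ with $a'+b'<\kappa_0\gamma$. Use the general case of
Subsection~\ref{subsec:system}, with $N$ large and $\ep=(a'+b')/N$. For
$|\im\sigma|<C$, the number $\alpha=a'-\im\sigma$ satisfies the hypothesis
of Theorem~\ref{thm:inverse} with $c=\min(a',b')-C$. Hence, for
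$f\in\CI_c(X_0^\circ)$, the function $\cR(\sigma)f$ continues
holomorphically as $\rho^{-\imath\tau}P_\sigma^{-1}\rho^{\imath\tau}f$.
Different values of $\alpha$ give the same function, by uniqueness of
analytic continuation. By \eqref{eq:incl},
$$
\|\rho^{b'+\im\sigma}P_\sigma^{-1}F\|_{H^2}
\lesssim h\|\rho^{-a'+\im\sigma}F\|_{L^2}.
$$
Since $\im\tau=\im\sigma+O(h)$, $a'<a$ and $b'<b$, this gives
\eqref{eq:main-L2}. Holomorphy in the operator norm follows from this
bound and the density of $\CI_c(X_0^\circ)$.

Now let $g$ be asymptotically hyperbolic. Changing $x$ multiplies the
functions in \eqref{eq:main-Hs} by factors which are uniformly bounded
on $H^s_h(X_0)$, so the choice of $x$ is immaterial. Let $\cT(\sigma)$ be
the continuation of
$x^{-(n-1)/2+\imath\sigma}\cR(\sigma)x^{(n+1)/2-\imath\sigma}$. We first
show that for integers $N\geq0$,
\begin{equation}\label{eq:integer}
\|\cT(\sigma)\|_{H_h^{N-1}(X_0)\to H_h^N(X_0)}\lesssim h
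\quad\text{if}\quad N\geq\tfrac12-2\im\sigma+c,\quad c>0.
\end{equation}
Use the second case of Subsection~\ref{subsec:system}, with
$\alpha=N-\frac12$. Then
$\cT(\sigma)=x^{-(n-1)/2}P_\sigma^{-1}x^{(n+1)/2}$. By
Theorem~\ref{thm:inverse} it suffices to check that
\begin{equation}\label{eq:compare}
\|u\|_{H^N_h(X_0)}\lesssim\|x^{\frac{n-1}2}u\|_{\cX^{N+1}_\alpha},\qquad
\|x^{\frac{n+1}2}u\|_{\cY_\alpha^{N-1}}\lesssim\|u\|_{H_h^{N-1}(X_0)}.
\end{equation}
Away from $Y$ this follows from \eqref{eq:incl}. Near $Y$, let
$j=|\beta|$ and let $I$ list the non-zero letters of $\beta$. Then
\begin{align*}
x^{-\alpha}G_\beta\,x^{\frac{n-1}2}&=x^{n/2}(hZ)^I(h\pa_x)^{N-j},\\
x^{-\alpha}\tilde G_\beta\,x^{\frac{n+1}2}&=
\begin{cases}
x^{n/2}(hZ)^I(h\pa_x)^{N-j-1},&j<N,\\
x^{n/2}\,x(hZ)^I,&j=N.
\end{cases}
\end{align*}
Multiplication by $x^{n/2}$ is an isomorphism from $H^0_h(X_0)$ to $L^2$.
The first formula produces all derivatives of order at most $N$, which
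gives the first inequality in \eqref{eq:compare}. In the second
inequality, the terms with $\tilde m_\beta\leq N-1$ involve at most $N-1$
derivatives of $u$ in total, and are bounded as required. The remaining
terms have $|I|=j=N$, and are measured in $H^{-1}$. For these, write
$(hZ)^Iu\in H^{-1}_h(X_0)$ as $u_0+\sum hV_iu_i$, with $V_i$ smooth vector
fields and $\|u_i\|_{H^0_h(X_0)}\lesssim\|u\|_{H_h^{N-1}(X_0)}$. Since the
$xV_i$ are $0$-vector fields, the bound follows. This proves
\eqref{eq:integer}.

For general $s$, write $s=N+t$ with $0\leq t<1$, and fix $\sigma$ with
$|\im\sigma|<C$. We interpolate along a bounded holomorphic family of
spectral parameters. For small $\delta>0$ and $0\leq\re z\leq1$ put
$$
\vartheta(z)=\frac z{1-\delta z},\qquad
\sigma(z)=\sigma-\frac\imath2\big(\vartheta(z)-\vartheta(t)\big).
$$
The function $\vartheta$ is bounded, $\re\vartheta(z)\leq\vartheta(\re z)$,
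and $\vartheta(t)\geq t$. Thus $\sigma(z)-\sigma$ is bounded, and
$$
\tfrac12-2\im\sigma(z)\leq\tfrac12+2C-t+\vartheta(\re z).
$$
Since $s>\frac12+2C$, the right side is less than $N$ for $\re z=0$. It is
also bounded by a number less than $N+1$ on the whole strip, if $\delta$
is small. By \eqref{eq:integer}, $\cT(\sigma(z))$ is a holomorphic family
of norm $O(h)$ from $H^N_h(X_0)$ to $H_h^{N+1}(X_0)$. On $\re z=0$ it also
has norm $O(h)$ from $H_h^{N-1}(X_0)$ to $H^N_h(X_0)$. These spaces form a
complex interpolation scale uniformly in $h$, since extension by a
higher order reflection is uniformly bounded on them. Stein's
interpolation theorem at $z=t$ gives \eqref{eq:main-Hs}.
\end{proof}

\subsection{Resonances beyond strips}\label{subsec:beyond}
For an even metric $\cR(\sigma)$ is meromorphic on $\Cx$, and its poles
are the resonances. From now on Sobolev spaces are taken with $h=1$.

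\begin{thm}\label{thm:res}
Let $g_0$ be an even asymptotically hyperbolic metric. Let $D_j$,
$j\geq1$, be non-empty open subsets of $\{\im\sigma<-(n+1)/2\}$ with
$\sup_{D_j}\im\sigma\to-\infty$. Then there is an even metric $g$ which
has a resonance in every $D_j$, and for which $x^2(g-g_0)$ vanishes to
infinite order at $Y$. If $g_0$ is non-trapping, so is $g$. After
finitely many $D_j$ are discarded, $x^2g$ can be taken in any given
$\CI(X_0)$ neighborhood of $x^2g_0$.
\end{thm}

Write $g_0=x^{-2}(dx^2+g_x)$ near $Y$, and let $r=-\log x$. For a real
smooth function $\omega(r)$ supported where $r$ is large, put
$$
g_\omega=\frac{dx^2+e^{2\omega}g_x}{x^2},\qquad
\|\omega\|_{\gamma,m}=\max_{l\leq m}\sup_re^{\gamma r}|\omega^{(l)}(r)|.
$$
We call $\omega$ \emph{flat} if all these norms are finite. In that case
$g_\omega$ is even and has the same Taylor series as $g_0$. We write
$\cR$ and $\cR_\omega$ for the resolvents of $g_0$ and $g_\omega$. The
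difference of the Laplacians is
\begin{equation}\label{eq:V}
V_\omega=\Delta_{g_\omega}-\Delta_{g_0}
=-(n-1)\omega'\pa_r+(e^{-2\omega}-1)x^2\Delta_{g_x}.
\end{equation}

We use three facts about even metrics, due to Mazzeo and Melrose
\cite{MM}, Guillarmou \cite{Gui}, and Joshi and S\'a Barreto \cite{JS}.
They are collected in \cite[Sections~1, 3.2 and 3.3]{Gui-poles}. Let
$\zeta=\frac{n-1}2-\imath\sigma$.
\begin{enumerate}
\item For $\beta>0$, the family $\cR(\sigma):x^\beta L^2\to x^{-\beta}L^2$
is meromorphic in $\im\sigma>-\beta$. By ellipticity the target may be
replaced by $x^{-\beta}H^2$.
\item $\cR=\cR'+\cR''$, where $\cR'$ is a holomorphic family of order
$-2$ in the small $0$-calculus, and so maps $L^2$ to $H^2$. The kernel of
$\cR''$ relative to $dg_0$ is $(xx')^\zeta k_\sigma$, with
$$
k_\sigma\in\rho_{\mathrm{ff}}^{-2\zeta}\CI(X_0\times_0X_0)
+\CI(X_0\times X_0),
$$
and the smooth factors are meromorphic in $\sigma$. Here
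$X_0\times_0X_0$ is the blow-up of $X_0\times X_0$ along the diagonal of
$Y\times Y$, and $\rho_{\mathrm{ff}}$ defines its front face.
\item Let $S_\sigma$ be the operator with kernel $k_\sigma|_{Y\times Y}$.
Then $-2\imath\sigma S_\sigma$ is the scattering matrix. It is a
pseudodifferential operator with principal symbol
$2^{2\imath\sigma}\Gamma(\imath\sigma)\Gamma(-\imath\sigma)^{-1}
|\eta|^{-2\imath\sigma}$.
\end{enumerate}

\begin{lemma}\label{lemma:create}
Let $\gamma\geq n+1$, and let $D\subset\{\im\sigma<-\gamma/2\}$ be open and
non-empty. For any $m$ there are $\omega\in\CI_c(\RR)$, supported
arbitrarily far out and with $\|\omega\|_{\gamma,m}$ arbitrarily small,
such that $g_\omega$ has a resonance in $D$.
\end{lemma}

\begin{proof}
For $\im\sigma<-(n+1)/2$ we have $\re(-2\zeta)>2$. Each derivative on
$X_0\times X_0$ costs one power of $\rho_{\mathrm{ff}}$, so $k_\sigma$ is
meromorphic in this half plane with values in
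$\mathcal C^2(X_0\times X_0)$. Off the diagonal, the kernel of $S_\sigma$
is the boundary value of $(xx')^{-\zeta}\cR(\sigma)$. It is therefore
symmetric, and it is real for $\sigma\in\imath\RR$. For such $\sigma$,
outside a discrete set, (iii) shows that
$$
\tr S_\sigma^2=\iint_{Y\times Y}k_\sigma^2>0.
$$
By meromorphy, $\tr S_\sigma^2\neq0$ off a discrete subset of the half
plane. By Lidskii's theorem $S_\sigma$ then has a non-zero eigenvalue.

Fix a real $\chi\in\CI_c((0,1))$, $\chi\neq0$. Let $T_\sigma$ be the
compact operator on $L^2((0,1)\times Y)$ with kernel
$$
(n-1)\zeta\,\chi'(t)\,e^{\imath\sigma(t+t')}k_\sigma(y,y').
$$
It is the tensor product of $S_\sigma$ and a rank one operator. The
latter has trace $(n-1)\zeta\int\chi'(t)e^{2\imath\sigma t}dt$, which is a
non-zero entire function. So we can choose $\sigma_1\in D$, not a pole of
any of the families above, such that $T_{\sigma_1}$ has a non-zero
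eigenvalue. Let $\beta=-\im\sigma_1$ and
$$
\omega_R(r)=e^{-2\beta R}\chi(r-R),
$$
where $R\to\infty$ along a sequence with $e^{2\imath R\re\sigma_1}=1$. As
$2\beta>\gamma$, we have $\|\omega_R\|_{\gamma,m}\to0$.

Consider $K_R(\sigma)=V_{\omega_R}\cR(\sigma)$ on the $L^2$ functions
supported in $R\leq r\leq R+1$. Identify this space with
$L^2((0,1)\times Y)$ by setting $t=r-R$ and multiplying by
$x^{-(n-1)/2}$. The part $\cR'$ contributes $O(e^{-2\beta R})$ in norm.
For $\cR''$, \eqref{eq:V} and the $\mathcal C^2$ bound give
$$
V_{\omega_R}(x^\zeta k_\sigma)=e^{-2\beta R}x^\zeta
\big((n-1)\zeta\chi'(t)\,k_\sigma|_{Y\times Y}+O(e^{-R})\big).
$$
Also $dg_0=x^{-(n-1)}(1+O(x))\,dr\,dg_Y$. The powers of $x$ and $x'$ thus
combine to $(xx')^{-\imath\sigma}=e^{\imath\sigma(2R+t+t')}$. Uniformly for
$\sigma$ near $\sigma_1$, we obtain
$$
K_R(\sigma)=e^{2(\imath\sigma-\beta)R}\big(T_\sigma+O(e^{-R})\big)
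+O(e^{-2\beta R}).
$$
In particular $K_R(\sigma_1+z/R)\to e^{2\imath z}T_{\sigma_1}$ in norm,
locally uniformly in $z\in\Cx$.

The operator $\Id+e^{2\imath z}T_{\sigma_1}$ fails to be invertible exactly
on a non-empty discrete set. Take a closed disc $W$ which meets this set
only at its center $z_0$. Suppose that, for arbitrarily large $R$,
$\cR_{\omega_R}$ has no pole in $\sigma_1+W/R$. By the resolvent identity,
$$
(\Id+K_R(\sigma))^{-1}=\Id-V_{\omega_R}\cR_{\omega_R}(\sigma)
$$
is then holomorphic there. It is bounded uniformly in $R$ for
$z\in\pa W$, and hence at $z_0$ by the maximum principle. But then the
limit $\Id+e^{2\imath z_0}T_{\sigma_1}$ is invertible, a contradiction. So
for large $R$ there is a resonance in $\sigma_1+W/R\subset D$.
\end{proof}

\begin{lemma}\label{lemma:keep}
Let $\beta>0$, and suppose that $g_0$ has a resonance $\sigma_1$ in an
open set $D\subset\{\im\sigma>-\beta\}$. Then $g_\omega$ has a resonance
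in $D$ for every flat $\omega$ with $\|\omega\|_{2\beta,1}$ sufficiently
small.
\end{lemma}

\begin{proof}
Take a closed disc $W\subset D$ centered at $\sigma_1$ and containing no
other resonance. Choose $k\geq0$ with
$\oint_{\pa W}(\sigma-\sigma_1)^k\cR(\sigma)\,d\sigma\neq0$. By
\eqref{eq:V}, the norm of $V_\omega:x^{-\beta}H^2\to x^\beta L^2$ is
$O(\|\omega\|_{2\beta,1})$. Thus
$\cR_\omega=\cR(\Id+V_\omega\cR)^{-1}$ is uniformly close to $\cR$ on
$\pa W$, and the same integral for $\cR_\omega$ is non-zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
Choose points in the $D_j$ with distinct imaginary parts. These tend to
$-\infty$, so after reordering and shrinking the $D_j$ we may assume that
$$
D_j\subset\{-\beta_{j+1}<\im\sigma<-\beta_j\},\qquad
\tfrac{n+1}2\leq\beta_1<\beta_2<\cdots\to\infty.
$$
We construct $\omega_j\in\CI_c(\RR)$ and $\delta_j>0$ inductively,
starting from $\delta_0=1/4$. Apply Lemma~\ref{lemma:create} to the even
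metric $g_{\omega_1+\dots+\omega_{j-1}}$. It gives $\omega_j$ such that
$g_{\omega_1+\dots+\omega_j}$ has a resonance in $D_j$, and
$$
\|\omega_j\|_{2\beta_j,j}<2^{-j}\min_{i<j}\delta_i.
$$
By Lemma~\ref{lemma:keep}, choose $\delta_j$ so that a resonance in $D_j$
survives every further flat perturbation whose norm
$\|\cdot\|_{2\beta_{j+1},1}$ is less than $\delta_j$.

The sum $\omega=\sum\omega_j$ converges in every norm
$\|\cdot\|_{\gamma,m}$, so it is flat. Its tail after the $j$th term has
norm less than $\delta_j$ in the sense just specified. Hence $g=g_\omega$
has a resonance in every $D_j$. Given $m$, we can discard finitely many
$D_j$ so that $2\beta_1\geq m$, and then make $\|\omega\|_{m,m}$ as small
as we wish. This makes $x^2(g-g_0)$ small in $\mathcal C^m(X_0)$.

Finally, choose $r_1$ so that $\pa_r(e^{2r}g_x)\geq e^{2r}g_x$ for
$r\geq r_1$, and take all $\omega_j$ supported in $r>r_1$. Since
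$|\omega'|\leq1/4$, unit speed geodesics of $g$ satisfy
$\ddot r\geq\frac14(1-\dot r^2)$ in $r\geq r_1$. A geodesic which meets
$\{r>r_1\}$ therefore escapes in at least one direction. So any complete
geodesic of $g$ contained in a compact set is also a geodesic of $g_0$.
\end{proof}

\begin{cor}\label{cor:res}
Let $\Phi_1,\Phi_2$ be increasing and tend to $+\infty$. The metric $g$ in
Theorem~\ref{thm:res} can be chosen to have infinitely many resonances
in $\im\sigma>-\Phi_1(|\re\sigma|)$, and at least $\Phi_2(t)$ distinct
resonances in $|\sigma|\leq t$ for all large $t$.
\end{cor}

\begin{proof}
For each large integer $j$, choose $t_j>0$ with $\Phi_1(t_j)>j+1$. Take
the set $\{\re\sigma>t_j,\ -j-1<\im\sigma<-j\}$, together with
$\lceil\Phi_2(j+2)\rceil$ disjoint discs inside $\{|\sigma+\imath j|<1\}$.
Apply the theorem to the collection of all these sets.
\end{proof}

Starting from hyperbolic space, one obtains simply connected examples
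whose sectional curvatures are arbitrarily close to $-1$.

\begin{rem}
For $\kappa=1$ and $\gamma\geq n+1$, the depth $\gamma/2$ in
Theorem~\ref{thm:strip} cannot be increased. Given $C>\gamma/2$, run the
induction above for a non-trapping $g_0$, with
$\gamma/2\leq\beta_j\uparrow C$ and $D_j\subset\{\re\sigma>j\}$. The limit
$g_\omega$ is non-trapping and has an expansion to order $\gamma$. In the
$j$th use of Lemma~\ref{lemma:keep}, join $\pa W$ to the upper half plane
by a path in $\{\re\sigma>j,\ \im\sigma>-\beta_{j+1}\}$ which avoids the
poles. Take $\delta_j$ so small that the Neumann series in that proof
also converges along the path. This series does not require flatness.
It continues $\cR_\omega$ along the path and around $\pa W$, with a
non-zero contour integral. Thus $\cR_\omega$ is not holomorphic in any
region $|\im\sigma|<C$, $\re\sigma>\sigma_0$.
\end{rem}

\end{document}
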